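\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\V}{\mathcal V}
\newcommand{\WW}{\mathcal W}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Vortices with arbitrary splay and bend constants]{Vortices and convergence
of Ginzburg-Landau and Landau-de Gennes minimizers with arbitrary splay and bend constants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study minimizers of planar Ginzburg-Landau and Landau-de Gennes energies whose
splay and bend constants are arbitrary positive numbers. For vector fields with
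boundary degree $-D$, and for $Q$-tensors with boundary degree $\pm D$, we prove that
exactly $D$ vortices form, and we expand the minimal energy up to $o(1)$. We also
prove smooth convergence away from the vortices and describe the minimizers at every
scale between the vortex core and the domain.
\end{abstract}
\maketitle

\section{Introduction}

The theory of Bethuel, Brezis and H\'elein \cite{BBH} describes the point defects of a
planar order parameter whose elastic energy is the Dirichlet integral. For a liquid
crystal film this is the one-constant approximation. The Frank energy density of a
planar unit director $n$ is
\begin{equation}\label{frank}
\tfrac12K_1(\dv n)^2+\tfrac12K_3(\curl n)^2,
\end{equation}
and the splay constant $K_1$ differs in general from the bend constant $K_3$. In that
case the maximum principle is lost, the phase no longer solves a linear equation, and
vortices of negative degree are not radial.

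Let $\Omega\subset\R^2=\C$ be a smooth, bounded, simply connected domain and let
$g\in C^\infty(\p\Omega;S^1)$. We consider
\begin{gather*}
E_\e(u;O):=\int_O\Big(W(u,\nabla u)+\frac{(1-|u|^2)^2}{4\e^2}\Big)\,dx,\\
I(\e):=\min\{E_\e(u;\Omega):\ u\in H^1(\Omega;\C),\ u=g\text{ on }\p\Omega\},
\end{gather*}
and write $E_0$ for $E_\e$ when $|u|=1$. Fix $p\in\{1,2\}$. The density $W(u,\xi)$ is
smooth, is a quadratic form in $\xi\in\R^{2\times2}$, and satisfies:
\begin{itemize}
\item[(W1)] $\Lambda^{-1}|\xi|^2\le W(u,\xi)\le\Lambda|\xi|^2$ for some $\Lambda>0$;
\item[(W2)] the energy is invariant under the rotations
$u(x)\mapsto e^{-ip\sigma}u(e^{i\sigma}x)$ and the reflection
$u(x)\mapsto\overline{u(\bar x)}$, the set $O$ being moved accordingly.
\end{itemize}
If $u=n^p$ with $n=e^{i\theta}$, rotation invariance makes $W$ a quadratic form with
constant coefficients in $\dv n=in\cdot\nabla\theta$ and $\curl n=n\cdot\nabla\theta$.
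The reflection removes the mixed term. Hence $W$ reduces to \eqref{frank} with some
$K_1,K_3>0$.

There are two main examples. The anisotropic Ginzburg-Landau energy has $p=1$ and
\begin{equation}\label{GL}
W=\tfrac12K_1(\dv u)^2+\tfrac12K_3(\curl u)^2-\min\{K_1,K_3\}\det\nabla u .
\end{equation}
The last term is a null Lagrangian, so it does not affect minimizers. The planar
Landau-de Gennes energy has $p=2$,
$Q=\frac12\big(\begin{smallmatrix}u_1&u_2\\u_2&-u_1\end{smallmatrix}\big)$ and
\begin{equation}\label{LdG}
W=\tfrac12L_1|\nabla Q|^2+\tfrac12L_4\,\chi(|u|)\,Q_{kl}\,\p_kQ_{ij}\p_lQ_{ij},
\qquad |L_4|<2L_1 .
\end{equation}
Here $\chi$ equals $1$ near $[0,1]$ and cuts off the cubic term at large $|u|$, so that
(W1) holds. Then $K_1=2L_1-L_4$ and $K_3=2L_1+L_4$. Both examples realize every pair
$K_1,K_3>0$.

For the Dirichlet integral, the asymptotics of minimizers were found in \cite{BBH} and
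\cite{St}; see \cite{MRV} for general vacuum manifolds. Bauman, Park and Phillips
\cite{BPP} treated thin Landau-de Gennes films without the cubic term. For \eqref{GL},
Colbert-Kelly and Phillips \cite{CP} settled the case of positive degree, in which the
optimal vortex is purely splayed or purely bent. Negative degree is harder. Kowalczyk,
Lamy and Smyrnelis \cite{KLS} constructed entire solutions of negative degree for small
anisotropy. The closest work to ours is that of Golovaty, Mironescu and Sternberg
\cite{GMS}. They developed $\eta$-ellipticity, bad discs and compactness for minimizers
of negative degree, and obtained finer results when $K_1/K_3$ is close to $1$. To our
knowledge, the following problem has remained open, both for \eqref{GL} with negative
degree and for \eqref{LdG}: for general $K_1/K_3$, determine which vortices occur and
expand $I(\e)$ up to $o(1)$. We solve it in this paper.

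Throughout, we assume
\[
\deg g=d_0D,\qquad D\ge1,\qquad d_0\in\{-1,1\},\qquad (p,d_0)\ne(1,1).
\]
Set $m:=1-d_0/p\in\{2,\frac32,\frac12\}$ and $A(\psi):=K_1\cos^2\psi+K_3\sin^2\psi$,
and write $\langle\cdot\rangle$ for the mean over a period. The function
$\lambda\mapsto\langle\sqrt{A/(A+\lambda)}\rangle$ decreases from $\infty$ to $0$ on
$(-\min A,\infty)$. So there is a unique $\lambda$ at which it equals $1/m$, and
$\lambda\neq0$ since $m\ne1$. Define
\begin{equation}\label{const}
P:=-\sqrt{1+\lambda/A},\qquad b:=2\pi\big\langle\sqrt{A(A+\lambda)}-A\big\rangle,
\qquad c_*:=mb-\pi\lambda .
\end{equation}
The solution of $\psi_*'=P(\psi_*)$, $\psi_*(0)=0$, satisfies
$\psi_*(\varphi+2\pi)=\psi_*(\varphi)-2\pi m$. Therefore
\[
U_\sigma(re^{i\varphi}):=e^{ip(\varphi+\psi_*(\varphi+\sigma))},\qquad\sigma\in\R,
\]
are maps of degree $d_0$. They are the rotations of $U_0$, and they are the homogeneous
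disclinations of Dzyaloshinskii \cite{Dz}. If $K_1=K_3$, then $c_*=\pi K_1/p^2$.

Let $\Gamma(R)$ be the minimum of $E_1(\cdot\,;B_R)$ with boundary value $U_0$. Let $\V$
be the set of maps $u\in H^1_{loc}(\overline\Omega\setminus\{a_1,\dots,a_D\};S^1)$ which
equal $g$ on $\p\Omega$ and have degree $d_0$ around each $a_i$. The points $a_i$ may be
any $D$ distinct points of $\Omega$. With
$\Omega_r:=\Omega\setminus\bigcup_i\overline{B_r(a_i)}$, the core energy and the
renormalized energy are
\[
\gamma:=\lim_{R\to\infty}\big(\Gamma(R)-c_*\log R\big),\qquad
\WW(u):=\lim_{r\to0}\Big(E_0(u;\Omega_r)-Dc_*\log\frac1r\Big).
\]
Our first result is the energy expansion.

\begin{theorem}[Energy expansion]\label{T1}
The limit $\gamma$ exists in $\R$, and $\WW(u)$ exists in $(-\infty,\infty]$ for every
$u\in\V$. The functional $\WW$ attains a finite minimum on $\V$, and
\[
I(\e)=Dc_*\log\frac1\e+D\gamma+\min_\V\WW+o(1)\qquad\text{as }\e\to0.
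\]
\end{theorem}

The second result shows that vortices of higher degree do not occur, however strong the
anisotropy.

\begin{theorem}\label{T2}
Let $\e_n\to0$ and let $u_n$ be minimizers for $I(\e_n)$. Along a subsequence there is a
minimizer $u_*\in\V$ of $\WW$, with singular set $a=\{a_1,\dots,a_D\}\subset\Omega$, such
that
\[
u_n\to u_*\qquad\text{in }H^1_{loc}(\overline\Omega\setminus a)
\text{ and in }C^\infty_{loc}(\Omega\setminus a).
\]
\end{theorem}

For the proofs of these theorems, the main step is a sharp lower bound on annuli. The
usual bound is obtained by discarding the radial derivative. This fails here, because
the density contains a product of the radial and the angular derivative, which has no
sign. We use instead that the graphs of the maps $U_\sigma$ foliate
$(\R^2\setminus\{0\})\times S^1$. They form a field of extremals in the sense of
Weierstrass, as in Moser's theory \cite{Mo}. Expanding the density around the slope of
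this field gives Lemma~\ref{ann}. The resulting bound is affine in the degree, exact in
degree $d_0$ and negative in degree $0$. It follows that a vortex of degree $jd_0$,
$j\ge2$, costs more than $j$ vortices of degree $d_0$.

The third result describes the minimizers near a vortex. A \emph{local minimizer} is a
map that minimizes the energy with respect to compactly supported perturbations.

\begin{theorem}\label{T3}
In Theorem~\ref{T2} the subsequence can be chosen so that the following holds. There are
$\alpha,r_0>0$, points $x_i^n\to a_i$ and angles $\sigma_i^n\to\sigma_i$ such that, for
all $l\ge0$ and $\e_n\le|x|\le r_0$,
\begin{align}
|x|^l\,\big|\nabla^l\big(u_n(x_i^n+x)-U_{\sigma_i^n}(x)\big)\big|
&\le C_l\big((\e_n/|x|)^\alpha+|x|^\alpha\big),\label{neck1}\\
|x|^l\,\big|\nabla^l\big(1-|u_n(x_i^n+x)|^2\big)\big|&\le C_l\,\e_n^2/|x|^2.\label{neck2}
\end{align}
The maps $u_n(x_i^n+\e_n\,\cdot)$ converge in $C^\infty_{loc}(\R^2)$ to an entire local
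minimizer $v_i$ of $E_1$, with
\[
v_i-U_{\sigma_i}=O(|x|^{-\alpha})\ \text{ at infinity},\qquad
\int_{\R^2}(1-|v_i|^2)^2\,dx=2c_* .
\]
Moreover $\e_n^{-2}(1-|u_n|^2)^2\,dx\rightharpoonup2c_*\sum_i\delta_{a_i}$.
\end{theorem}

\begin{cor}\label{C1}
There is an entire local minimizer of $E_1$ of degree $d_0$. Every entire local minimizer
$v$ with $E_1(v;B_R)=O(\log R)$ satisfies $|v|\to1$ at infinity, and its degree is not
$jd_0$ for any $j\ge2$.
\end{cor}

These statements extend results of Brezis, Merle and Rivi\`ere \cite{BMR} and Shafrir
\cite{Sh} for the Dirichlet integral.

The convergence in Theorems~\ref{T2} and~\ref{T3}, and the matching of the core with the
far field in Theorem~\ref{T1}, need derivative estimates that are uniform in $\e$ and do
not use a maximum principle. We obtain them by the method which Feng, Hong and Mei
\cite{FHM} used for the uniaxial limit of the Beris-Edwards system; see also \cite{HX}.
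One writes the equation in a frame attached to the nearest point of the vacuum manifold.
In this frame the Hessian of the potential is coercive in the normal direction, so the
singular term has a good sign in every differentiated energy estimate. Smallness of a
scale invariant norm then controls the elastic terms. We carry this out in
Lemma~\ref{small} and apply it at every scale between $\e$ and $1$. For minimizers of
anisotropic energies, uniform H\"older estimates under a small energy assumption are due
to Contreras and Lamy \cite{CL}.

We also use three classical devices: the comparison of $I(\e)$ with $I(2\e)$, from del
Pino and Felmer \cite{DF}; the grouping of bad discs by scale, from \cite{BBH,St}; and
Widman's hole filling \cite{Wi}.

We close with two remarks.

\begin{remark}
The excluded case $(p,d_0)=(1,1)$ is the one in which $m=0$. For the density \eqref{GL}
it is covered by \cite{CP}.
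\end{remark}

\begin{remark}
We do not prove that the core $v_i$ is unique up to symmetries, or that it has only one
zero. Non-minimizing critical points appear only in Lemma~\ref{small}.
\end{remark}

Section 2 contains the a-priori estimates. Theorems~\ref{T1} and~\ref{T2} are proved in
Section 3, and Theorem~\ref{T3} and Corollary~\ref{C1} in Section 4. Section 5 gives the
regularity at scale $\e$.

\section{A-priori estimates}

We write $\A(r_1,r_2):=\{r_1<|x|<r_2\}$. Constants $C$ never depend on $\e$ or on the
radii of annuli.

\subsection{Properties of the density}

For $x=re^{i\varphi}\ne0$ and $u\ne0$ we put
\[
t:=\log r,\qquad e_\varphi:=ix/|x|,\qquad u=\rho\,e^{ip(\varphi+\psi)},\quad\rho>0 .
\]
The angle $\psi$ is defined modulo $2\pi/p$. Let $q:=1+P$ and
\[
M(x,u):=\frac{p\,q(\psi)}{r}\,\frac{iu}{|u|}\otimes e_\varphi .
\]
Then $\nabla U_\sigma=M(x,U_\sigma)$ for every $\sigma$. Since $\lambda\ne0$, the function
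$q$ has no zero, so
\begin{equation}\label{Msize}
C^{-1}\le|x|\,|M(x,u)|\le C .
\end{equation}
Let $C_0\ge1$ be the constant in Lemma~\ref{reg} below. We call $u$ \emph{admissible} on
an annulus if it lies in $H^1$ and $\frac12\le|u|\le C_0$ there. We set
\[
\D_\e(u;O):=\int_O\Big(|\nabla u-M(x,u)|^2+\frac{(1-|u|^2)^2}{\e^2}\Big)\,dx .
\]
On annuli with another centre, $M$ and $\D_\e$ are translated to that centre.

\begin{lemma}\label{ann}
There are $R_0\ge2$, $\kappa>0$ and smooth $2\pi/p$-periodic functions $H,h$ with the
following property. Let $R_0\e\le r_1<r_2$, and let $u$ be admissible on
$\A=\A(r_1,r_2)$ with degree $jd_0$. Put
\[
\ell_j:=jc_*+(j-1)(\pi\lambda-b),\qquad
\beta(r):=\int_0^{2\pi}\big(H(\psi)+h(\psi)(\rho-1)\big)(re^{i\varphi})\,d\varphi .
\]
Then
\begin{equation}\label{cal}
\frac{\D_\e(u;\A)}{C}-\frac{C\e^2}{r_1^2}
\le E_\e(u;\A)-\ell_j\log\frac{r_2}{r_1}-\beta(r_2)+\beta(r_1)
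\le C\D_\e(u;\A)+\frac{C\e^2}{r_1^2}.
\end{equation}
Moreover $c_*>0$, and
\begin{equation}\label{gap}
E_\e(u;\A)\ge(jc_*+\kappa)\log\frac{r_2}{r_1}-C\qquad\text{if }j\notin\{0,1\}.
\end{equation}
\end{lemma}

\begin{proof}
Since $W$ is quadratic in $\xi$,
\begin{equation}\label{split}
W(u,\nabla u)=W(u,\nabla u-M)+r^{-2}L,\qquad L:=r^2\big(W_\xi(u,M):\nabla u-W(u,M)\big).
\end{equation}
By (W2), $L$ is an affine function of $\rho_t,\rho_\varphi,\psi_t,\psi_\varphi$. Its
coefficients are smooth functions of $(\rho,\psi)$ alone, $2\pi/p$-periodic in $\psi$.

Suppose first that $\rho\equiv1$. For $n=e^{i(\varphi+\psi)}$ we have
\[
r\dv n=-\psi_t\sin\psi+(1+\psi_\varphi)\cos\psi,\qquad
r\curl n=\psi_t\cos\psi+(1+\psi_\varphi)\sin\psi .
\]
With $B(\psi):=(K_3-K_1)\sin\psi\cos\psi$, formula \eqref{frank} gives
\[
r^2W=\tfrac12(K_1+K_3-A)\psi_t^2+B\psi_t(1+\psi_\varphi)+\tfrac12A(1+\psi_\varphi)^2 .
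\]
The matrix $M$ corresponds to $\psi_t=0$ and $1+\psi_\varphi=q$. Since
$Aq(2-q)=A(1-P^2)=-\lambda$, we obtain
\[
L=qB\psi_t+qA(1+\psi_\varphi)-\tfrac12q^2A=qB\psi_t+qA\psi_\varphi-\tfrac\lambda2 .
\]
The function $qB$ is odd and $\pi$-periodic, so it has a $\pi$-periodic primitive $H$.

For a general admissible $u$, we replace $\rho$ by $1$ in the coefficients of $L$. Let
$h(\psi)$ and $\tilde h(\psi)$ be the resulting coefficients of $\rho_t$ and
$\rho_\varphi$. The product rule gives
\begin{equation}\label{null}
L=qA\psi_\varphi-\tfrac\lambda2+\p_t\big(H+h(\rho-1)\big)
+\p_\varphi\big(\tilde h(\rho-1)\big)+O\big(|\rho-1|(1+r|\nabla u|)\big).
\end{equation}
Along a circle, $\psi$ changes by $2\pi(jd_0/p-1)$, which is a multiple of $2\pi/p$. Also
$\langle qA\rangle=-b/2\pi$ by \eqref{const}. Hence
\[
\int_0^{2\pi}\big(qA\psi_\varphi-\tfrac\lambda2\big)\,d\varphi
=(1-jd_0/p)\,b-\pi\lambda=\ell_j .
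\]
We integrate \eqref{split} over $\A$, with $dx=r^2\,dt\,d\varphi$. By \eqref{Msize} and
Young's inequality, the remainder in \eqref{null} contributes at most
\begin{align*}
C\int_\A|\rho-1|\Big(\frac1{r^2}+\frac{|\nabla u-M|}{r}\Big)dx
\le\int_\A\frac{(1-\rho^2)^2}{8\e^2}\,dx+\frac{C\e^2}{r_1^2}
+\frac{C}{R_0^2}\int_\A|\nabla u-M|^2\,dx .
\end{align*}
For large $R_0$, this and (W1) prove \eqref{cal}.

For $u=U_\sigma$ we have $\D_\e=0$, and $\beta$ equals the constant
$\beta_*:=\int_0^{2\pi}H(\psi_*)\,d\varphi$. Letting $\e\to0$ in \eqref{cal}, we find
\begin{equation}\label{EU}
E_0(U_\sigma;\A)=c_*\log(r_2/r_1).
\end{equation}
In particular $c_*>0$. Next, $\sqrt{A(A+\lambda)}<A+\lambda/2$ because $\lambda\neq0$, so
$b<\pi\lambda$. As $\beta$ is bounded, \eqref{gap} for $j\ge2$ follows from \eqref{cal}
with $\kappa:=\min\{\pi\lambda-b,c_*\}$. For $j\le-1$ we have $jc_*+\kappa\le0$, and
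\eqref{gap} is trivial.
\end{proof}

Suppose now that $u$ is admissible with degree $d_0$. The function $\psi_*$ is a
diffeomorphism of $\R$, and $\psi$ and $\psi_*$ change by the same amount along a circle.
So we can write $\psi=\psi_*(\varphi+s)$ with a single-valued function $s$, which we call
the \emph{orientation} of $u$. Then
\[
\nabla u-M=\frac u\rho\otimes\nabla\rho
+p\,\frac{iu}\rho\otimes\Big(\rho P\,\nabla s+\frac{(\rho-1)q}{r}\,e_\varphi\Big).
\]
Therefore, on annuli $\A$ with inner radius at least $\e$,
\begin{equation}\label{equiv}
C^{-1}\D_\e(u;\A)\le\int_\A\Big(|\nabla\rho|^2+|\nabla s|^2+\frac{(1-\rho)^2}{\e^2}\Big)dx
\le C\D_\e(u;\A).
\end{equation}

\begin{lemma}\label{glue}
Let $r\ge R_0\e$ and let $u$ be admissible on $\A=\A(r,2r)$ with degree $d_0$. Put
$\D:=\D_\e(u;\A)$ and let $\sigma$ be the mean of $s$ over $\A$. Then
$|\beta-\beta_*|\le C\D^{1/2}$ on $[r,2r]$. For either boundary circle, there is an
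admissible map $v$ which equals $u$ on that circle and $U_\sigma$ on the other, with
\[
\D_\e(v;\A)\le C\D,\qquad|E_\e(v;\A)-c_*\log2|\le C\big(\D+\D^{1/2}+\e^2/r^2\big).
\]
If $|u|=1$, then $|v|=1$.
\end{lemma}

\begin{proof}
By \eqref{equiv} and the Poincar\'e and trace inequalities, the mean of
$|s-\sigma|+|\rho-1|$ over each circle is at most $C\D^{1/2}$. This gives the bound on
$\beta$. Let $\zeta$ be the affine function of $|x|$ which is $1$ on the chosen circle and
$0$ on the other. Let $v$ have modulus $1+\zeta(\rho-1)$ and orientation
$\sigma+\zeta(s-\sigma)$. Then \eqref{equiv} and the Poincar\'e inequality give
$\D_\e(v;\A)\le C\D$. The last estimate follows from \eqref{cal} for $v$.
\end{proof}

\subsection{Some a-priori estimates}

The first estimate holds at scale $\e$. It is standard, and we prove it in Section 5.

\begin{lemma}\label{reg}
There are $\mu\in(0,1)$ and $C_0\geq1$ such that every minimizer $u$ for $I(\e)$,
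$\e\le1$, satisfies
\begin{equation}\label{hold}
|u|\le C_0,\qquad|u(x)-u(y)|\le C_0\,(|x-y|/\e)^\mu .
\end{equation}
Moreover $u$ is smooth in $\Omega$, and $\e^l|\nabla^lu(x)|\le C_l$ when
$\dist(x,\p\Omega)\ge\e$. The same bounds hold for entire local minimizers.
\end{lemma}

The next lemma follows the method of \cite{FHM}.

\begin{lemma}\label{small}
There is $\eta_0>0$ with the following property. Let $\e\le r$, and let $u$ be a smooth
critical point of $E_\e$ in $B_r$ which satisfies \eqref{hold} and
$E_\e(u;B_r)\le\eta_0$. Then for all $l\ge0$,
\[
r^l|\nabla^lu|\le C_l,\qquad r^l|\nabla^l(1-|u|^2)|\le C_l\,\e^2/r^2\qquad\text{in }B_{r/2}.
\]
\end{lemma}

\begin{proof}
By scaling we take $r=1$. Put $w:=\frac12(|u|^2-1)$. If $|w(x)|>\frac14$ at some
$x\in B_{3/4}$, then \eqref{hold} gives $|w|\ge\frac18$ on a disc $B_{c\e}(x)$. This is
impossible for small $\eta_0$. So in $B_{3/4}$ we can write
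\[
u=\sqrt{1+2w}\;e^{i\vartheta},\qquad z:=(w,\vartheta),\qquad|w|\le\tfrac14 .
\]
Here $e^{i\vartheta}$ is the nearest point of $S^1$ and $w$ is a normal coordinate. The
energy density becomes $\frac12\mathbb A(z)[\nabla z,\nabla z]+\e^{-2}w^2$, where
$\mathbb A$ is smooth, periodic in $\vartheta$ and uniformly positive definite. The
Euler-Lagrange equation reads
\begin{equation}\label{rot}
-\dv\big(\mathbb A(z)\nabla z\big)+\tfrac12\mathbb A_z(z)[\nabla z,\nabla z]
+2\e^{-2}(w,0)=0 .
\end{equation}
The singular term is linear and acts only on the normal coordinate.

Let $\zeta$ be a cut-off function in $B_{3/4}$ and let $l\ge1$. We apply a derivative
$\p^l$ of order $l$ to \eqref{rot} and test with $\zeta^2\p^lz$. In the term containing
$\mathbb A_z$ we move one derivative onto the test function. Summing over $\p^l$ and using
Young's inequality, we obtain
\begin{equation}\label{diff}
\int\zeta^2\Big(|\nabla^{l+1}z|^2+\frac{|\nabla^lw|^2}{\e^2}\Big)dx
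\le C\int\big(|\nabla\zeta|^2|\nabla^lz|^2+\zeta^2\Pi_l^2\big)\,dx .
\end{equation}
Here $\Pi_l$ is the sum of the products $|\nabla^{i_1}z|\cdots|\nabla^{i_k}z|$ with
$k\ge2$, $1\le i_1,\dots,i_k\le l$ and $i_1+\dots+i_k=l+1$.

For $l=1$ we have $\Pi_1=|\nabla z|^2$. The inequality $\|f\|_{L^2}\le C\|\nabla f\|_{L^1}$
for $f=\zeta|\nabla z|^2$ gives
\[
\int\zeta^2|\nabla z|^4\,dx\le C\eta_0\int\big(\zeta^2|\nabla^2z|^2
+|\nabla\zeta|^2|\nabla z|^2\big)\,dx .
\]
For small $\eta_0$ the first term is absorbed in \eqref{diff}. Thus $\nabla z$ is bounded
in $H^1_{loc}(B_{3/4})$.

Let $l\ge2$ and suppose that $\nabla z$ is bounded in $H^{l-1}_{loc}(B_{3/4})$. The
derivatives of $z$ of orders $1,\dots,l-1$ are then locally bounded in every $L^k$,
$k<\infty$. The only product in $\Pi_l$ with a factor of order $l$ is
$|\nabla z||\nabla^lz|$. By Ladyzhenskaya's inequality,
\[
\int\zeta^2|\nabla z|^2|\nabla^lz|^2\,dx\le C\|\zeta\nabla^lz\|_{L^4}^2
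\le C\|\zeta\nabla^lz\|_{L^2}\|\nabla(\zeta\nabla^lz)\|_{L^2}
\le C+C\|\zeta\nabla^{l+1}z\|_{L^2}.
\]
So \eqref{diff} bounds $\nabla z$ in $H^l_{loc}(B_{3/4})$. By induction, all derivatives
of $z$ are bounded in $B_{1/2}$. The first component of \eqref{rot} then bounds
$\e^{-2}w$ and all its derivatives.
\end{proof}

\begin{lemma}\label{comp}
Let $\e_n\to0$, and let $u_n$ be smooth local minimizers of $E_{\e_n}$ in an open set $O$.
Assume that they satisfy \eqref{hold} and have locally bounded energy. Then, along a
subsequence, $u_n$ converges in $C^\infty_{loc}(O)$ and $\e_n^{-2}(1-|u_n|^2)$ is bounded
in $C^l_{loc}(O)$ for every $l$.
\end{lemma}

\begin{proof}
Along a subsequence, $u_n\rightharpoonup u$ in $H^1_{loc}$ with $|u|=1$, and the energy
densities converge to a Radon measure. The set $\Sigma$ of its atoms of mass at least
$\eta_0$ is locally finite. By Lemma~\ref{small} the conclusion holds in
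$O\setminus\Sigma$.

Suppose that $0\in\Sigma$. Choose $r$ so small that $\overline{B_{2r}}\subset O$ contains
no other point of $\Sigma$ and $E_0(u;B_{2r})<\eta_0$. On $\overline{\A(r,2r)}$ we have
$u_n=\rho_nue^{i\chi_n}$, where $\chi_n\to0$ and $\rho_n-1=O(\e_n^2)$ in $C^1$. Let
$\zeta:=|x|/r-1$. We compare $u_n$ with the map that equals $u$ in $B_r$ and
$(1+\zeta(\rho_n-1))ue^{i\zeta\chi_n}$ in $\A(r,2r)$. This gives
$\limsup_nE_{\e_n}(u_n;B_{2r})\le E_0(u;B_{2r})<\eta_0$, a contradiction. Hence $\Sigma$
is empty.
\end{proof}

\section{Proof of Theorems \ref{T1} and \ref{T2}}

Fix a small $\delta>0$ and let $\Omega'$ be the $2\delta$-neighbourhood of $\Omega$. Choose
$G\in C_c^\infty(\R^2;\C)$ with $G=g$ on $\p\Omega$ and $|G|=1$ on
$\Omega'\setminus\Omega$. We extend minimizers by $G$ outside $\Omega$, and put
\[
J(\e):=I(\e)-Dc_*\log(1/\e).
\]
We begin with a rough form of the expansion.

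\begin{lemma}\label{rough}
For small $\e$ we have $|J(\e)|\le C$, and every minimizer $u$ satisfies
$\e^{-2}\int_\Omega(1-|u|^2)^2\,dx\le C$.
\end{lemma}

\begin{proof}
Choose distinct points $a_1,\dots,a_D\in\Omega$. As the degrees add up to $\deg g$, there
is a map in $\V$ which is smooth away from these points and equals $U_0(x-a_i)$ near
$a_i$. Multiply it by $|x-a_i|/\e$ in each $B_\e(a_i)$. By \eqref{EU}, this shows
$J(\e)\le C$.

Now let $u$ be a minimizer with $\e^{-2}\int_\Omega(1-|u|^2)^2\,dx\le K$. In this part of
the proof, constants may depend on $K$. Let $X$ be a maximal $\e$-separated subset of
$\{x\in\Omega:|u|<\frac12\}$. By \eqref{hold}, $X$ has at most $N=N(K)$ points, and
$|u|\ge\frac12$ in $\Omega'\setminus\bigcup_{x\in X}B_\e(x)$.

Call $r\in[R_0\e,\delta]$ \emph{good} if no distance between two points of $X$ lies in
$(r/8,8r)$. The good radii form at most $N^2+1$ closed intervals, of total logarithmic
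length at least $\log(1/\e)-C$. Consecutive intervals are separated by a factor of at
least $64$.

Let $[r_1,r_2]$ be one of these intervals. No distance lies in $(r_1/8,8r_2)$. Hence
$|x-x'|\le r_1/8$ is an equivalence relation on $X$, and different classes are at least
$8r_2$ apart. Choose any point $x$ in each class. The annuli $x+\A(r_1,r_2)$ lie in
$\Omega'$ and are disjoint, and $u$ is admissible on them. Their degrees do not depend on
the choice of points, and add up to $d_0D$. Each annulus of an earlier interval lies in
the hole of an annulus of the present one. So all the annuli obtained from all the
intervals are disjoint.

Denote these annuli by $\A_k$, their degrees by $j_kd_0$, and their logarithmic widths by
$T_k$. Then $\sum_kj_kT_k\ge D\log(1/\e)-C$. We use \eqref{cal} when $j_k=1$ and
\eqref{gap} when $j_k\notin\{0,1\}$. Since $E_0(G;\Omega'\setminus\Omega)\le C$, we obtain
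\begin{equation}\label{master}
\kappa\sum_{j_k\notin\{0,1\}}T_k+\frac1C\sum_{j_k=1}\D_\e(u;\A_k)
+E_\e\Big(u;\Omega'\setminus\bigcup_{j_k\ne0}\A_k\Big)\le J(\e)+C .
\end{equation}
In particular $J(\e)\ge-C(K)$.

It remains to remove the assumption on the potential. Every minimizer $u$ for $I(\e)$
satisfies
\begin{equation}\label{double}
\frac3{16\e^2}\int_\Omega(1-|u|^2)^2\,dx=E_\e(u;\Omega)-E_{2\e}(u;\Omega)
\le J(\e)-J(2\e)+Dc_*\log2 .
\end{equation}
Put $K_0:=\frac{16}3Dc_*\log2$. For each $\e$ below a fixed $\e_0$, either
$J(\e)\ge J(2\e)$, or the assumption holds with $K=K_0$ and so $J(\e)\ge-C(K_0)$. We double
$\e$ until the second case occurs or $\e$ exceeds $\e_0$. As $I\ge0$, this shows
$J(\e)\ge-C$. The bound on the potential now follows from \eqref{double}.
\end{proof}

Next we locate the vortices.

\begin{lemma}\label{struct}
Let $\e_n\to0$ and let $u_n$ be minimizers. Along a subsequence there are points
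$x_i^n\to a_i$, with $a_1,\dots,a_D\in\Omega$ distinct, such that for every open
$O\subset\Omega$,
\begin{equation}\label{local}
E_{\e_n}(u_n;O)\le C+C\int_O\big(\e_n+\min_i|x-x_i^n|\big)^{-2}dx .
\end{equation}
There is $r_0>0$ such that \eqref{neck2} and $|x|^l|\nabla^lu_n(x_i^n+x)|\le C_l$ hold for
$\e_n\le|x|\le r_0$. There is $R\ge R_0$ such that $u_n$ is admissible with degree $d_0$
on $x_i^n+\A(R\e_n,r_0)$, and
\begin{equation}\label{defect}
\D_{\e_n}\big(u_n;x_i^n+\A(R\e_n,r_0)\big)\le C .
\end{equation}
\end{lemma}

\begin{proof}
By Lemma~\ref{rough}, inequality \eqref{master} holds with a bounded right-hand side.
Along a subsequence the number of good intervals is constant, and the logarithmic length
of each one is bounded or tends to infinity. We discard those of bounded length. Then
\eqref{master} still holds for the remaining annuli, with a larger constant. Its first
term shows that all remaining $j_k$ are $0$ or $1$ for large $n$. So each interval has
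exactly $D$ classes of degree $d_0$.

A class of one interval is a union of classes of the preceding one, and the degrees add.
Hence a class of degree $d_0$ contains exactly one preceding class of degree $d_0$. These
classes thus form $D$ increasing chains. We take a point $x_i^n$ in the first class of the
$i$-th chain and use it as the centre of all annuli in that chain. These annuli cover the
radii in $[\e_n,\delta]$ up to a set of bounded logarithmic length. In particular, the last
interval ends at a radius bounded away from $0$. So the points $x_i^n$ stay apart, and we
may assume that they converge to distinct points $a_i\in\overline\Omega$. Inequality
\eqref{local} follows from \eqref{master} and \eqref{Msize}.

Suppose that $a_i\in\p\Omega$. For small $r$ with $r\ge C\dist(x_i^n,\p\Omega)$, a fixed
fraction of the circle $\p B_r(x_i^n)$ lies outside $\Omega$. There $u_n=G$, so
$|\nabla u_n-M|\ge c/r-C$ by \eqref{Msize}. The second term in \eqref{master} then tends to
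infinity, which is impossible. So $a_i\in\Omega$. Choose $r_0$ such that the discs
$B_{4r_0}(a_i)$ are disjoint and lie in $\Omega$.

Suppose that, for some $l$, one of the two pointwise bounds fails. Then the corresponding
quotient tends to infinity along a subsequence of points with $|x|=r_n\in[\e_n,r_0]$. By
Lemma~\ref{reg}, $r_n/\e_n\to\infty$. The maps $u_n(x_i^n+r_n\,\cdot)$ are local minimizers
of $E_{\e_n/r_n}$ on $\A(\frac12,2)$, and their energy is bounded by \eqref{local}. This
contradicts Lemma~\ref{comp}.

By \eqref{neck2} with $l=0$, $u_n$ is admissible on $x_i^n+\A(R\e_n,r_0)$ for large $R$.
This annulus overlaps an annulus of the $i$-th chain, so the degree is $d_0$. On the
annuli of the chain, $\D_{\e_n}$ is bounded by \eqref{master}. The other radii have bounded
logarithmic length, so there it is bounded by \eqref{local} and \eqref{Msize}. This proves
\eqref{defect}.
\end{proof}

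\begin{proof}[Proof of Theorems \ref{T1} and \ref{T2}]
We first show that $\gamma$ and $\WW$ exist. Extending a minimizer by $U_0$ and using
\eqref{EU}, we see that $\Gamma(R)-c_*\log R$ is nonincreasing. It is bounded below by
Lemma~\ref{rough}, applied with $\Omega=B_1$ and $g=U_0$. So $\gamma$ exists, and
$\Gamma(R)\ge c_*\log R+\gamma$. By (W2) and scaling, $\Gamma(r/\e)$ is the minimum of
$E_\e(\cdot\,;B_r)$ with boundary value $U_\sigma$, for every $\sigma$.

Let $u\in\V$. As $|u|=1$, the quantity $\D_\e$ does not depend on $\e$, and we may let
$\e\to0$ in Lemmas~\ref{ann} and~\ref{glue}. If $\D_\e(u;B_r(a_i))=\infty$ for some $i$ and
all small $r$, then $\WW(u)=\infty$ by \eqref{cal}. Otherwise $\beta(r)\to\beta_*$ as
$r\to0$ around each $a_i$, by Lemma~\ref{glue}. Then \eqref{cal} and the Cauchy criterion
show that $\WW(u)$ exists and is finite.

We next prove the upper bound. Let $\WW(u)<\infty$, and write $o_r(1)$ for quantities that
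do not depend on $\e$ and tend to $0$ with $r$. We keep $u$ in $\Omega_{2r}$. In
$a_i+\A(r,2r)$ we use Lemma~\ref{glue} to pass from $u$ on the outer circle to some
$U_\sigma(x-a_i)$ on the inner one. In $B_r(a_i)$ we insert a minimizer with this boundary
value. Thus
\[
I(\e)\le E_0(u;\Omega_{2r})+D\big(c_*\log2+\Gamma(r/\e)\big)+o_r(1).
\]
Letting $\e\to0$ and then $r\to0$, we find
\begin{equation}\label{upper}
\limsup_{\e\to0}J(\e)\le\inf_\V\WW+D\gamma .
\end{equation}

For the lower bound, take the subsequence given by Lemma~\ref{struct}. By \eqref{local} and
Lemma~\ref{comp}, we may assume that $u_n\to u_*$ weakly in
$H^1_{loc}(\overline\Omega\setminus a)$ and in $C^\infty_{loc}(\Omega\setminus a)$. We may
also assume that $1-|u_n|^2=O(\e_n^2)$ locally uniformly in $\Omega\setminus a$. Then
$u_*\in\V$, and \eqref{defect} shows that $\nabla u_*-M(x-a_i,u_*)$ is square integrable
near $a_i$. Consequently
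\[
\lim_{n\to\infty}\D_{\e_n}\big(u_n;a_i+\A(r,2r)\big)=o_r(1).
\]
By Lemma~\ref{glue}, we can extend $u_n|_{B_r(a_i)}$ to $B_{2r}(a_i)$ with a boundary value
$U_\sigma(x-a_i)$. Hence, for large $n$,
\[
E_{\e_n}(u_n;B_r(a_i))\ge\Gamma(2r/\e_n)-c_*\log2-o_r(1)
\ge c_*\log(r/\e_n)+\gamma-o_r(1).
\]
Put $\Delta_n(r):=E_{\e_n}(u_n;\Omega_r)-E_0(u_*;\Omega_r)$. We have shown that, for large
$n$,
\begin{equation}\label{lower}
J(\e_n)\ge\Delta_n(r)+\WW(u_*)+D\gamma-o_r(1).
\end{equation}
By lower semicontinuity, $\liminf_n\Delta_n(r)\ge0$. By the smooth convergence,
$\limsup_n\Delta_n(r)$ does not depend on the small radius $r$. Comparing \eqref{lower}
with \eqref{upper}, we conclude that $u_*$ minimizes $\WW$, that
$J(\e_n)\to\WW(u_*)+D\gamma$, and that $\Delta_n(r)\to0$. Every sequence $\e_n\to0$ has
such a subsequence, so Theorem~\ref{T1} follows.

Finally, $\Delta_n(r)\to0$ and lower semicontinuity give
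\begin{equation}\label{out}
\int_{\Omega_r}W(u_n,\nabla u_n)\,dx\to E_0(u_*;\Omega_r),\qquad
\int_{\Omega_r}\frac{(1-|u_n|^2)^2}{\e_n^2}\,dx\to0 .
\end{equation}
Expanding the quadratic form, we get
$\int_{\Omega_r}W(u_n,\nabla u_n-\nabla u_*)\,dx\to0$. By (W1) the convergence is strong in
$H^1(\Omega_r)$. This proves Theorem~\ref{T2}.
\end{proof}

\section{Smooth convergence near the vortices}

In this section we combine Lemma~\ref{ann} with the rotation invariance to prove
Theorem~\ref{T3}. We take the subsequence of Section 3, fix $i$, translate $x_i^n$ to the
origin and omit the index $n$. We write $\D(r_1,r_2):=\D_\e(u;\A(r_1,r_2))$.

\begin{lemma}\label{decay}
There is $\alpha_0>0$ such that, for $2R\e\le r\le r_0/2$,
\[
\D(r/2,2r)^{1/2}\le C\big((\e/r)^{\alpha_0}+r^{\alpha_0}\big).
\]
\end{lemma}

\begin{proof}
Let $R\e\le r_1$ and $4r_1\le r_2\le r_0$. Let $\sigma'$ and $\sigma''$ be the means of the
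orientation over $\A(r_1,2r_1)$ and $\A(r_2/2,r_2)$. We build a competitor $v$ with $v=u$
outside $B_{r_2}$. In $\A(r_2/2,r_2)$ we pass from $u$ to $U_{\sigma''}$ by
Lemma~\ref{glue}. In $\A(2r_1,r_2/2)$ we put $v=U_{\sigma''}$.

To define $v$ in $B_{2r_1}$, we extend $u|_{B_{r_1}}$ by Lemma~\ref{glue} to a map with
boundary value $U_{\sigma'}$. We then apply to this map the rotation in (W2) with angle
$\sigma''-\sigma'$, which turns $U_{\sigma'}$ into $U_{\sigma''}$. The rotation changes
neither the energy in $B_{r_1}$, nor $\beta(r_1)$, nor $\D_\e$.

By minimality, $E_\e(u;\A(r_1,r_2))\le E_\e(v;\A(r_1,r_2))$. We apply \eqref{cal} to both
sides. The logarithmic terms and the boundary terms cancel, and we are left with
\begin{equation}\label{hole}
\D(r_1,r_2)\le C\big(\D(r_1,2r_1)+\D(r_2/2,r_2)\big)+C\e^2/r_1^2 .
\end{equation}

Let $N\ge1$ be the largest integer with $2^N\le\min\{r/(R\e),r_0/r\}$, and put
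$\Phi(k):=\D(2^{-k}r,2^kr)$. For $2\le k\le N$, inequality \eqref{hole} gives
\[
\Phi(k-1)\le\nu\,\Phi(k)+C4^{k-N}
\]
with a fixed $\nu\in[\frac12,1)$. Also $\Phi(N)\le C$ by \eqref{defect}. Iterating, we find
\[
\Phi(1)\le C\nu^{N-1}+C\sum_{k=2}^N\nu^{k-2}4^{k-N}\le C\nu^N .
\]
The lemma follows with $4^{-\alpha_0}=\nu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Put $\omega(r):=(\e/r)^{\alpha_0}+r^{\alpha_0}$, and let $\sigma(r)$ be the mean of the
orientation over $\A(r,2r)$. By \eqref{equiv}, Lemma~\ref{decay} and the Poincar\'e
inequality,
\[
|\sigma(r')-\sigma(r)|\le C\omega(r)\qquad\text{for }r/2\le r'\le r,\quad 2R\e\le r\le r_0/2 .
\]
Let $\sigma_i^n:=\sigma(\sqrt\e)$. We sum over the dyadic radii between $r$ and $\sqrt\e$.
Since $\omega(\sqrt\e)\le\omega(r)$, this gives $|\sigma(r)-\sigma_i^n|\le C\omega(r)$.
Therefore
\[
\|u(r\,\cdot)-U_{\sigma_i^n}\|_{L^2(\A(1,2))}\le C\omega(r).
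\]
By Lemma~\ref{struct}, the same difference is bounded in every $C^l$. Interpolation then
bounds it by $C_l\,\omega(r)^{1/2}$ in $C^l(\A(1,2))$. After decreasing $r_0$, this proves
\eqref{neck1} with $\alpha=\alpha_0/2$ for $|x|\ge2R\e$. For $\e\le|x|\le2R\e$ it follows
from Lemma~\ref{reg}. Estimate \eqref{neck2} is part of Lemma~\ref{struct}.

We reduce $\sigma_i^n$ modulo $2\pi$ and pass to a subsequence with
$\sigma_i^n\to\sigma_i$. By Lemma~\ref{reg} we may also assume that
$u_n(x_i^n+\e_n\,\cdot)\to v_i$ in $C^\infty_{loc}(\R^2)$. The limit is a local minimizer
of $E_1$. By \eqref{neck1} and \eqref{neck2},
\begin{equation}\label{far}
|\nabla^l(v_i-U_{\sigma_i})|\le C_l|x|^{-l-\alpha},\qquad
\big|1-|v_i|^2\big|\le C|x|^{-2}\qquad\text{for }|x|\ge1 .
\end{equation}

Let $v$ be a smooth critical point of $E_1$, with energy density $e(v)$. The tensor
$e(v)\,\mathrm{Id}-(\nabla v)^TW_\xi(v,\nabla v)$ is divergence free, and its trace is
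$\frac12(1-|v|^2)^2$. This yields the Pohozaev identity
\begin{equation}\label{poh}
\frac12\int_{B_r}(1-|v|^2)^2\,dx
=r\int_{\p B_r}\Big(e(v)-\p_rv\cdot W_\xi(v,\nabla v)\frac x{|x|}\Big).
\end{equation}
For $v=v_i$, the right-hand side tends to $c_*$ as $r\to\infty$, by \eqref{far},
\eqref{EU} and $\p_rU_\sigma=0$. So $\int_{\R^2}(1-|v_i|^2)^2\,dx=2c_*$.

Consider finally the measure $\e_n^{-2}(1-|u_n|^2)^2\,dx$, and fix $T\geq1$. Its mass in
$B_{T\e_n}(x_i^n)$ tends to $\int_{B_T}(1-|v_i|^2)^2\,dx$. Its mass in
$x_i^n+\A(T\e_n,r_0)$ is at most $CT^{-2}$ by \eqref{neck2}. Its mass in $\Omega_{r_0/2}$
tends to $0$ by \eqref{out}. Letting $T\to\infty$ proves the last assertion.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
The first assertion is contained in Theorem~\ref{T3}. Let $v$ be an entire local minimizer
with $E_1(v;B_R)=O(\log R)$. There are radii $R_n\to\infty$ with
\begin{equation}\label{circle}
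R_n\int_{\p B_{R_n}}e(v)\le C .
\end{equation}
By \eqref{poh}, $1-|v|^2\in L^2(\R^2)$. Then \eqref{hold} gives $|v|\to1$ at infinity.

Suppose that the degree is $jd_0$ with $j\ge2$. On $\p B_{R_n}$ write
$v=\rho e^{i(jd_0\varphi+\chi)}$, where $\chi$ has mean in $[0,2\pi]$. By \eqref{circle},
$\chi$ and $\rho$ are bounded in $H^1(0,2\pi)$, and $R_n(1-\rho)$ is bounded in
$L^2(0,2\pi)$. So linear interpolation of $\rho$ and $\chi$ joins $v$ to $e^{ijd_0\varphi}$
across $\A(R_n/2,R_n)$ with bounded energy. We fill $B_{R_n/2}$ using the upper bound in
Lemma~\ref{rough}, with $D=j$. By minimality,
\[
E_1(v;B_{R_n})\le jc_*\log R_n+C .
\]
This contradicts \eqref{gap} for large $n$.
\end{proof}

\section{Appendix: Local regularity and proof of Lemma \ref{reg}}

We use three results from Giaquinta's book \cite{Gi}.
\begin{itemize}
\item[(i)] Let $\Phi\ge0$ be bounded on $[3,4]$ and let $\nu<1$. If
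$\Phi(r)\le\nu\Phi(r')+C(r'-r)^{-4}$ for all $3\le r<r'\le4$, then $\Phi(3)$ is bounded in
terms of $\nu$ and $C$.
\item[(ii)] In the plane, a bound $\int_{B_r(y)}|\nabla u|^2\le Cr^{2\mu}$ for all small
discs gives a local bound on the $C^{0,\mu}$ seminorm of $u$ (Morrey).
\item[(iii)] A H\"older continuous $H^1$ solution of a smooth, strongly elliptic
quasilinear system with quadratic growth in the gradient is smooth. Its derivatives obey
interior bounds that depend only on the system and on its $C^{0,\mu}$ and $H^1$ norms.
\end{itemize}

\begin{proof}[Proof of Lemma \ref{reg}]
We rescale so that $\e=1$, extend $u$ by $G$, and work near an arbitrary point, which we
take as the origin. The rescaled $G$ is bounded in $C^1$, and the rescaled boundary is
uniformly smooth. For an entire local minimizer we take $G=0$.

Put $\Phi(r):=\int_{B_r}(|\nabla u|^2+|u|^4)\,dx$. For $3\le r<r'\le4$, let $\zeta$ be a
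cut-off function between $B_r$ and $B_{r'}$, and compare $u$ with $u-\zeta(u-G)$. We use
(W1) and $|\nabla\zeta|^2|u|^2\le|u|^4+C(r'-r)^{-4}$ to get
\[
\Phi(r)\le C\big(\Phi(r')-\Phi(r)\big)+C(r'-r)^{-4}.
\]
After filling the hole, (i) gives $\Phi(3)\le C$. So $u$ is bounded in $H^1(B_3)$ and in
$L^8(B_3)$. In particular $\int_{B_r(y)}|u|^4\,dx\le Cr$ whenever $B_r(y)\subset B_3$.

Let $B_{2r}(y)\subset B_3$, and let $\zeta$ be a cut-off function between $B_r(y)$ and
$B_{2r}(y)$. If $B_{2r}(y)$ lies in the domain, we compare $u$ with $u-\zeta(u-\bar u)$,
where $\bar u$ is the mean of $u$ over $B_{2r}(y)\setminus B_r(y)$. If $y$ lies on the
boundary, we compare $u$ with $u-\zeta(u-G)$. In that case $u-G$ vanishes on a fixed
fraction of the annulus. In both cases the Poincar\'e inequality gives
\[
\int_{B_r(y)}|\nabla u|^2\,dx\le C\int_{B_{2r}(y)\setminus B_r(y)}|\nabla u|^2\,dx+Cr .
\]
We fill the hole and iterate, using the boundary estimate for discs that meet the boundary.
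This yields $\int_{B_r(y)}|\nabla u|^2\,dx\le Cr^{2\mu}$ for $y\in B_2$, small $r$ and some
$\mu\in(0,\frac12)$. By (ii) and the bound on $\Phi(3)$, $u$ is bounded in
$C^{0,\mu}(B_1)$. This is \eqref{hold}. Being bounded, $u$ solves the Euler-Lagrange
system, and (iii) gives the interior bounds on its derivatives.
\end{proof}

\end{document}
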